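\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, mathrsfs, dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathds{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ca}{\mathscr{C}}
\newcommand{\V}{\mathscr{V}}
\DeclareMathOperator{\diam}{diam}

\title[Bilinear RdF with convex sets]{Bilinear Rubio de Francia inequalities for collections of convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
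\keywords{Bilinear Fourier multipliers, orthogonality, convex sets}
\subjclass{42A45, 42B25}

\begin{document}

\begin{abstract}
To each of $N$ pairwise disjoint convex sets $\omega$ in the frequency plane attach the non-smooth bilinear projection
\[ \pi_\omega (f,g)(x):=\iint_\omega \widehat{f}(\xi) \widehat{g}(\eta) e^{2\pi i (\xi + \eta) x} \ud \xi \ud\eta . \]
Suppose only that none of the sets is elongated along the antidiagonal. We prove that for $1<p,q,s<\infty$ with $1/p+1/q=1/s$ the square function $(\sum_\omega|\pi_\omega(f,g)|^2)^{1/2}$ maps $L^p\times L^q$ to $L^s$ with norm $O_\eps(N^{\gamma+\eps})$, where
\[ \gamma=\max\Big(0,\ \frac1p-\frac12,\ \frac1q-\frac12,\ \frac12-\frac1s\Big). \]
This exponent is sharp, and it vanishes exactly in the local $L^2$ range. The geometric assumption cannot be dropped: without it the best constant has order $\sqrt N$ for all $p,q,s$, already for triangles.
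\end{abstract}

\maketitle

\section{Introduction}

Functions with disjoint Fourier supports are orthogonal in $L^2$, and Littlewood-Paley theory describes how much of this survives in $L^p$. On the line the answer is the theorem of Rubio de Francia \cite{RdF}: if $\mathcal I$ is any collection of disjoint intervals and $\widehat{\pi_If}:=\one_I\widehat f$, then
\[ \Big\|\Big(\sum_{I\in\mathcal I}|\pi_If|^2\Big)^{1/2}\Big\|_{L^p}\lesssim_p\|f\|_{L^p},\qquad 2\le p<\infty. \]
In the plane the shape of the pieces matters. Rectangles parallel to the axes are always allowed \cite{Journe}, whereas for $N$ equal sectors one has to take $2\le p\le4$ and accept the loss of a power of $\log N$ (see \cite{Cordoba}, \cite{ADHPR}).

The frequency space of a bilinear operator on the line is also a plane. Given a collection $\Omega$ of disjoint subsets of it, set
\[ T_\Omega(f,g):=\Big(\sum_{\omega\in\Omega}|\pi_\omega(f,g)|^2\Big)^{1/2},\qquad \pi_\omega(f,g)(x):=\iint_\omega\widehat f(\xi)\widehat g(\eta)e((\xi+\eta)x)\ud\xi\ud\eta, \]
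where $e(t):=e^{2\pi it}$. Throughout the paper
\[ 1<p,q,s<\infty,\qquad \frac1p+\frac1q=\frac1s,\qquad \gamma:=\max\Big(0,\ \frac1p-\frac12,\ \frac1q-\frac12,\ \frac12-\frac1s\Big), \]
and $C_{p,q}(\Omega)$ is the best constant in the inequality
\begin{equation}\label{eq:target}
\|T_\Omega(f,g)\|_{L^s}\le C\|f\|_{L^p}\|g\|_{L^q}.
\end{equation}
The general problem, which is the starting point of Bernicot and Vitturi in \cite{BV1}, is to decide for which collections such an orthogonality principle holds. It has been studied one shape at a time. Diagonal strips of equal width were treated by Lacey \cite{Lacey} with smooth cutoffs and by Bernicot \cite{B11} with sharp ones. With an $\ell^r$ sum, $r>2$, in place of the $\ell^2$ sum, there are bounds independent of $\Omega$ for smooth squares (Benea and Bernicot \cite{BB}), for non-smooth dyadic squares \cite{BV1} and for rectangles \cite{BV2}. The result closest to ours is the following recent one.

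\begin{theorem}[\cite{B26}]\label{thm:strips}
Let $\mathcal I$ be a collection of $N$ disjoint intervals and let $\chi_I$ be a smooth bump function adapted to $I$. The square function of the bilinear multipliers with symbols $\chi_I(\xi-\eta)$, $I\in\mathcal I$, maps $L^p\times L^q$ to $L^s$ with norm $O_{p,q,\eps}(N^{\gamma+\eps})$ for every $\eps>0$.
\end{theorem}

In this paper the pieces are convex sets of arbitrary sizes, eccentricities, orientations and boundaries, and the cutoffs are sharp. Even a single piece is then a delicate object. A half-plane gives a bilinear Hilbert transform, for which one needs uniform bounds \cite{GL1}. The disc was treated by Grafakos and Li \cite{GL2}, other particular convex sets appear in \cite{DG}, \cite{ST}, \cite{Ciccone}, and general ones are proposed for study in \cite{ST}.

Three examples show what can be expected. In the third we test \eqref{eq:target} on trigonometric polynomials, with norms taken as averages over a period. This is legitimate when no pair of frequencies lies on the boundary of a set $\omega$: multiply $f$ and $g$ by $\chi(\eps x)$, where $\widehat\chi\in C^\infty_c$, and let $\eps\to0$.

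\begin{example}\label{ex:row}
Take the squares $(n,n+1)\times(0,1)$, $0\le n<N$, with $\widehat f=\one_{(0,N)}$ and $\widehat g=\one_{(0,1)}$. Then $T_\Omega(f,g)=\sqrt N|g|^2$ and $\|f\|_{L^p}\sim N^{1/p'}$, so $C_{p,q}(\Omega)\gtrsim N^{1/p-1/2}$. Exchanging the variables gives $N^{1/q-1/2}$.
\end{example}

\begin{example}\label{ex:sectors}
Varying directions create a new obstruction. Take the truncated sectors
\[ \omega_n=\{N<\xi<2N,\ \ n<3N\log(\eta/\xi)<n+1\},\qquad 0\le n<N. \]
Let $\widehat f(\xi)=\psi(\xi/N)\xi^{iN}$ and $\widehat g(\eta)=\psi(\eta/N)\eta^{-iN}$, where $\psi\in C_c^\infty(1/2,4)$ equals $1$ on $[1,3]$. By van der Corput's lemma $|f(x)|+|g(x)|\lesssim\sqrt N(1+|x|)^{-1}$. Each $\omega_n$ has area $\sim N$, and the argument of $\widehat f(\xi)\widehat g(\eta)$ varies by at most $1/3$ on it. Hence $|\pi_{\omega_n}(f,g)(x)|\gtrsim N$ for $|x|\le c/N$, and $C_{p,q}(\Omega)\gtrsim N^{1/2-1/s}$.
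\end{example}

\begin{example}\label{ex:anti}
Let $\omega$ be a bounded open convex set whose diameter exceeds $10N$ times the oscillation of $\xi+\eta$ on $\omega$. Let $d$ be the supremum of the lengths of its horizontal chords, so that the translates $\omega_n=\omega+(nd,0)$, $n\in\Z$, are disjoint. Estimating the area of $\omega$ by horizontal and by antidiagonal slices, we find an antidiagonal chord of horizontal extent greater than $2Nd$. After a translation, $\omega$ therefore contains the points $(-kd,kd)$, $0\le k\le2N$. For $f=g=\sum_{k=0}^{2N}e(kdx)$ we get $|\pi_{\omega_n}(f,g)|=n+1$ when $N<n\le2N$. These $N$ sets thus have $C_{p,q}(\Omega)\gtrsim N^{1/s-1/2}$.
\end{example}

The last example singles out the following condition.

\begin{definition}
Let $K\ge1$. A bounded convex set $\omega$ is \emph{$K$-transversal} if
\[ \diam\omega\le K\,\big|\{\xi+\eta:(\xi,\eta)\in\omega\}\big|. \]
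An unbounded convex set is $K$-transversal if it is an increasing union of bounded $K$-transversal convex sets.
\end{definition}

Discs, rotated squares and rectangles parallel to the axes qualify with an absolute $K$. So do thin convex sets, strips and sectors whose direction stays away from the antidiagonal, with $K$ depending on the angle. Our main result says that the three examples contain all the obstructions of power type.

\begin{theorem}\label{mainthm}
Let $1<p,q,s<\infty$ with $1/p+1/q=1/s$, let $K\ge1$ and let $\eps>0$. For every collection $\Omega$ of $N$ disjoint $K$-transversal convex sets,
\[ \Big\|\Big(\sum_{\omega\in\Omega}|\pi_\omega(f,g)|^2\Big)^{1/2}\Big\|_{L^s}\lesssim_{p,q,K,\eps}N^{\gamma+\eps}\|f\|_{L^p}\|g\|_{L^q}. \]
In particular the constant is $O(N^\eps)$ when $p,q\ge2$ and $s\le2$.
\end{theorem}

By Examples \ref{ex:row} and \ref{ex:sectors} the exponent $\gamma$ is optimal for all $p,q$. With Example \ref{ex:anti} we also obtain a characterization. For $p,q\ge2$ and $s<2$, a translation invariant class of bounded open convex sets satisfies $C_{p,q}(\Omega)\lesssim_\eps(\#\Omega)^\eps$, for all $\eps>0$ and all finite disjoint subcollections $\Omega$, if and only if its members are $K$-transversal for a common $K$. Without transversality no orthogonality is left, for any exponents.

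\begin{theorem}\label{thm:general}
For all $p,q,s$ as above, the supremum of $C_{p,q}(\Omega)$ over collections of $N$ disjoint convex sets is comparable to $\sqrt N$, with constants depending only on $p,q$. The lower bound is achieved by triangles.
\end{theorem}

\begin{remark}
The case $N=1$ says that all convex sets are bilinear multipliers, uniformly. This is a step of our proof (Proposition \ref{prop:single}), and no bound for the bilinear Hilbert transform is assumed. Theorem \ref{mainthm} also holds, with the same proof, for the curved strips of Definition \ref{def:strip}, which need not be convex.
\end{remark}

\begin{remark}
For parallel strips Theorem \ref{mainthm} gives the non-smooth version of Theorem \ref{thm:strips}. It is conjectured in \cite{B26} that the term $1/2-1/s$ is superfluous for such strips; Example \ref{ex:sectors} shows that it is needed once the directions vary. We determine only the power of $N$, and not the finer behaviour of the factor $N^\eps$. In particular we do not recover the bounds of \cite{BB}, \cite{BV1}, \cite{BV2} for pointwise $\ell^r$ sums. Some consequences with no loss are given in \S\ref{sec:application}.
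\end{remark}

Theorem \ref{mainthm} is proved in \S\ref{sec:proof}. From \cite{BV1} we take the idea of using the variation norm Carleson theorem of \cite{OSTTW} in place of wave packets. We view $\pi_\omega(f,g)$ as a Stieltjes integral in $\xi$ and approximate it by Riemann sums. Young's theory \cite{Young} just fails to control these, and the missing cancellation comes from the frequencies of the output, much as it comes from a martingale in the stochastic sewing lemma \cite{Le}. The difficulty is that the partitions must depend on $x$, which destroys frequency localization. We let them be generated by a Poisson process whose intensity is smooth in $x$, so that the localization is restored on average. This is done in \S\ref{sec:tiles}--\S\ref{sec:strips}. Convex sets are decomposed in \S\ref{sec:decomp}, and the proof is completed in \S\ref{sec:end}. Theorem \ref{thm:general} is proved in \S\ref{sec:triangles}.

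\section{Proof of Theorem \ref{mainthm}}\label{sec:proof}

We may suppose that $N\ge2$ and, by Fatou's lemma, that the sets are open and bounded. Fix an integer $M$ with $|\xi|,|\eta|<M$ on all of them, and put $X:=[-M,M]$. Implicit constants may depend on the exponents and on the parameters $K$, $\kappa$, but never on $N$, $M$ or $\Omega$. We work with the trilinear forms
\[ \Lambda_\omega(f,g,h):=\int_\R\pi_\omega(f,g)\,h\ud x=\iint_\omega\widehat f(\xi)\widehat g(\eta)\widehat h(-\xi-\eta)\ud\xi\ud\eta, \]
and have to bound $\sum_\omega|\Lambda_\omega(f,g,h_\omega)|$ for $\mathbf h=\{h_\omega\}\in L^{s'}(\ell^2)$.

\subsection{Variation norms and tiles}\label{sec:tiles}
For an interval $I$ let
\[ \Ca_If(x):=\sup_{J\subset I}|\pi_Jf(x)|,\qquad \V^r_If(x):=\sup\Big(\sum_k|\pi_{J_k}f(x)|^r\Big)^{1/r}, \]
the second supremum being over finite families of disjoint intervals $J_k\subset I$. We omit $I$ when $I=\R$, and write $\V^r\mathbf h:=(\sum_\omega(\V^rh_\omega)^2)^{1/2}$. The only deep facts we use are
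\begin{equation}\label{eq:VC}
\|\V^rf\|_{L^t}\lesssim\|f\|_{L^t},\qquad\|\V^r\mathbf h\|_{L^t}\lesssim\|\mathbf h\|_{L^t(\ell^2)}\qquad(2<r<\infty,\ r'<t<\infty).
\end{equation}
The first is the main theorem of \cite{OSTTW}. For the second, the sparse bound \cite[Theorem 1]{DDU} gives $\int\V^rf\,|g|\lesssim\int(\mathcal M|f|^{t_0})^{1/t_0}\mathcal Mg$ for $t_0>r'$, where $\mathcal M$ is the Hardy-Littlewood maximal operator. Take $t_0<\min(2,t)$ and apply duality, Cauchy-Schwarz and the Fefferman-Stein inequality \cite{FS}.

A finite family of intervals has \emph{overlap} at most $k$ if no point is interior to more than $k$ of them. It then splits into $k$ families with disjoint interiors, so that
\begin{equation}\label{eq:overlap}
\sum_J(\Ca_{J\cap I}f)^r\le k\,(\V_I^rf)^r.
\end{equation}
Integration by parts shows that
\begin{equation}\label{eq:BV}
\Big|\int_Ia(\xi)\widehat f(\xi)e(x\xi)\ud\xi\Big|\le\big(\sup_I|a|+\operatorname{Var}_Ia\big)\,\Ca_If(x),
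\end{equation}
and in particular
\begin{equation}\label{eq:slow}
\Ca_If(y)\le(1+2\pi|I||x-y|)\,\Ca_If(x).
\end{equation}

A \emph{tile} is a product $I\times B$, where $I$ is a half-open dyadic interval, $B\subset X$ is a closed dyadic interval, and $|I||B|=1$.

\begin{lemma}\label{lem:tiles}
Let $f\in L^1\cap L^2$, $r>2$ and $\sigma>0$. There is a finite set of tiles $\P_\sigma$ such that:
\begin{enumerate}[i)]
\item if $S\subset X$ is a closed interval and $\Ca_Sf(x)>\sigma$, then $x\in I$ and $B\subset S$ for some $I\times B\in\P_\sigma$;
\item $\sum_{I\times B\in\P_\sigma}\one_I\lesssim(\V^rf/\sigma)^r$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair $(I,S)$ heavy if $I$ is dyadic, $S\subset X$ is a closed interval, $8\le|I||S|<16$, and $\Ca_Sf>\sigma$ at some point of $I$. By \eqref{eq:slow} we then have $\Ca_Sf\gtrsim\sigma$ on all of $I$. Since $\sigma/\|\widehat f\|_\infty\le|S|\le2M$ and $\Ca f\in L^2$, only finitely many $I$ occur.

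Go through these $I$ in order of decreasing length. As long as there is a heavy pair $(I,S)$ such that no tile $I'\times B'$ chosen so far has $I'\supset I$ and $B'\subset S$, select this pair and choose all tiles $I\times B$ with $B\subset S$. Each selection adds between $1$ and $16$ new tiles. So the process ends, and i) holds.

Suppose that $(I',S')$ was selected before $(I,S)$, that $I\cap I'\ne\emptyset$, and that a point $\xi$ lies in the left halves of both $S$ and $S'$. Then $I\subset I'$, and both $S$ and $S'$ contain $[\xi,\xi+4/|I'|]$. This interval contains some $B'$ with $I'\times B'$ already chosen, a contradiction. The same holds for right halves. Thus the selected $S$ lying over a given $x$ have overlap at most $2$, and ii) follows from \eqref{eq:overlap}.
\end{proof}

\subsection{Random discretization}\label{sec:random}
Fix $0<\kappa\le1$.

\begin{definition}\label{def:strip}
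A function $\phi:\R\to\R$ is \emph{admissible} if $Z(\xi):=\xi+\phi(\xi)$ satisfies $Z(b)-Z(a)\ge\kappa(b-a)$ for $a<b$, and $\R$ can be split into at most ten intervals on each of which $\phi$ is monotone. A \emph{curved strip} is a bounded set
\[ \Sigma=\{(\xi,\eta):\phi_-(\xi)<\eta<\phi_+(\xi)\}\subset X\times\R \]
with $\phi_-\le\phi_+$ admissible.
\end{definition}

A bounded region between two such graphs over an interval $(a,b)$ is of this form. Indeed, one extends both functions by $\phi_-(a+)$ to the left and by $\phi_+(b-)$ to the right, which only creates upward jumps.

Fix exponents $r_1,r_2,r_3\in(2,\infty)$ and $0<\theta\le1/3$ with
\begin{equation}\label{eq:exponents}
(1-\theta)\Big(\frac1{r_1}+\frac1{r_2}+\frac1{r_3}\Big)\ge1.
\end{equation}
We abbreviate $V_i:=\V^{r_i}f_i$. Fix $f_1$ with $|f_1|\le\one_F$ and $|F|<\infty$, and let $\P_\sigma$ be given by Lemma \ref{lem:tiles} for $f_1$ and $r_1$. Let $c_I$ be the center of $I$ and $\varrho(y):=(1+y^2)^{-1}$. For $\lambda\ge0$ and dyadic $B\subset X$ put
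\begin{align*}
u_B(x,\lambda)&:=\lambda\sum_{k\ge0}2^{-k(r_1+1)}\sum_{I:\,I\times B\in\P_{2^{-k}}}\varrho\Big(\frac{x-c_I}{(N+\lambda)|I|}\Big),\qquad U:=\sum_Bu_B,\\
W(x)&:=\sum_{k\ge0}2^{-k(r_1+1)}\sum_{I\times B\in\P_{2^{-k}}}\varrho\Big(\frac{x-c_I}{|I|}\Big).
\end{align*}
By Lemma \ref{lem:tiles} we have $\#\P_\sigma\lesssim M|F|\sigma^{-r_1}$. Hence $W$ is bounded, and $(u_B)_B$ is a smooth function of $(x,\lambda)$ with values in $\ell^1$. Directly from the definition,
\begin{gather}
U\le\lambda(N+\lambda)^2W,\qquad0\le\partial_\lambda u_B\le3u_B/\lambda,\label{eq:U}\\
|\partial_x^nu_B|+\lambda|\partial_x^n\partial_\lambda u_B|\lesssim_n\Big(\frac{|B|}{N+\lambda}\Big)^nu_B.\label{eq:smooth}
\end{gather}
Lemma \ref{lem:tiles} i) shows, for closed intervals $S\subset X$ and $0<\sigma\le1$, that
\begin{equation}\label{eq:pierce}
\Ca_Sf_1(x)\ge\sigma\quad\Longrightarrow\quad\sum_{B\subset S}u_B(x,\lambda)\gtrsim\lambda\sigma^{r_1+1}.
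\end{equation}
Since $\varrho((x-c_I)/|I|)\lesssim(\mathcal M\one_I(x))^2$, the Fefferman-Stein inequality and Lemma \ref{lem:tiles} ii) give $\|W\|_{L^t}\lesssim\|V_1^{r_1}\|_{L^t}\lesssim|F|^{1/t}$ for $1\le t<\infty$. Set
\[ \Psi_{f_1}:=(1+W)^4\big(V_1^{1-\theta}+V_1^{r_1+1}\big), \]
and note that $\Psi_{f_1}\ge(1+W)^4V_1$. By \eqref{eq:VC} and Cauchy-Schwarz, for finite $t$ and $r>2$,
\begin{equation}\label{eq:Psi}
\|\Psi_{f_1}\|_{L^t}\lesssim|F|^{1/t}\ \text{ if }t>\frac{r_1'}{1-\theta},\qquad\|(1+W)\V^rf_1\|_{L^t}\lesssim|F|^{1/t}\ \text{ if }t\ge2.
\end{equation}

Given $(x,\lambda)$, let $\Pi$ be the random multiset of dyadic intervals in which the multiplicities of the $B$ are independent Poisson variables with means $u_B(x,\lambda)$. Its cardinality $\#\Pi$ is Poisson with mean $U$. Write $\Pi\pm B$ for the result of adding or removing one copy of $B$, and $D_B\Phi(\Pi):=\Phi(\Pi+B)-\Phi(\Pi)$. We use two standard identities (see \cite[Chapters 4 and 19]{LP}). First, for bounded $\Phi$ and $\partial=\partial_x$ or $\partial_\lambda$,
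\begin{equation}\label{eq:derivative}
\partial\,\E\,\Phi(\Pi)=\sum_B\partial u_B\;\E\,D_B\Phi(\Pi).
\end{equation}
Second, for $\Phi\ge0$ we have Mecke's formula
\begin{equation}\label{eq:Mecke}
\sum_{\mathbf B}u_{B_0}\cdots u_{B_k}\,\E\,\Phi(\mathbf B;\Pi)=\E\sum_{\mathbf B\text{ in }\Pi}\Phi(\mathbf B;\Pi-B_0-\dots-B_k).
\end{equation}
Here $\mathbf B=(B_0,\dots,B_k)$, and the last sum is over ordered tuples of distinct members of $\Pi$, different copies counting as distinct.

Each finite $\Pi$ determines a way of rounding frequencies. For irrational $\xi\in X$ let
\begin{align*}
L_\Pi(\xi)&:=\max\big(\{-M\}\cup\{\min B:B\in\Pi,\ B\subset[-M,\xi]\}\big),\\
R_\Pi(\xi)&:=\min\big(\{M\}\cup\{\max B:B\in\Pi,\ B\subset[\xi,M]\}\big).
\end{align*}
These depend only on the members of $\Pi$ that are minimal under inclusion. Divide $[L_\Pi,R_\Pi]$ into $m:=2\lceil2/\kappa\rceil$ equal parts and round outwards. That is, let $\ell_\Pi(\xi)$ be the first division point to the left of $\xi$ if $\xi$ lies in the left half of $[L_\Pi,R_\Pi]$, and the first division point to the right of $\xi$ otherwise. Note that
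\begin{equation}\label{eq:snap}
\xi-L_\Pi\ge m(R_\Pi-\xi)\quad\Longrightarrow\quad\ell_\Pi=R_\Pi,
\end{equation}
and symmetrically on the left.

\begin{lemma}\label{lem:round}
If $\phi$ is admissible and $\Pi'\supset\Pi$, then
\[ Z(L_\Pi)+\frac\kappa2(\xi-L_\Pi)\le\xi+\phi(\ell_{\Pi'})\le Z(R_\Pi)-\frac\kappa2(R_\Pi-\xi). \]
\end{lemma}

\begin{proof}
We prove the upper bound, the lower one being symmetric. Its right side increases with $R_\Pi$, so we may take $\Pi'=\Pi$ and drop the subscript. We have
\[ \xi+\phi(\ell)=Z(\ell)+\xi-\ell\le Z(R)-\kappa(R-\ell)+\xi-\ell. \]
If $\ell>\xi$, this is at most $Z(R)-\kappa(R-\xi)$. If $\ell<\xi$, then $\xi$ lies in the left half, so that $\xi-\ell\le2(R-\xi)/m\le\kappa(R-\xi)/2$, and the claim follows again.
\end{proof}

\subsection{General estimate for curved strips}\label{sec:strips}

\begin{proposition}\label{prop:strips}
Let $f_1$ be as above, and let the other functions below belong to $L^2\cap L^3$.
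\begin{enumerate}[i)]
\item For every curved strip $\Sigma$ and every interval $I$,
\[ |\Lambda_\Sigma(\pi_If_1,f_2,f_3)|\lesssim\int\big(\log N\cdot\V_I^{r_1}f_1+N^{-1}\Psi_{f_1}\big)V_2V_3. \]
\item For every family of at most $N$ disjoint curved strips and $2<r\le\min_ir_i$,
\[ \sum_\Sigma|\Lambda_\Sigma(f_1,f_2,h_\Sigma)|\lesssim N^{C(r-2)}\int\big((1+W)\V^rf_1+\Psi_{f_1}\big)\,\V^rf_2\,\V^r\mathbf h, \]
where $C$ depends only on $r_1$ and $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The left sides are continuous for the $L^2$ norms of $f_2,f_3,h_\Sigma$, and the right sides for their $L^3$ norms. So we may assume that these are Schwartz functions. In ii) we take $I=\R$ and $f_3=h_\Sigma$. For a bounded symbol $a$ write
\[ \langle a\rangle_x:=\iiint_{\xi\in I\cap X}a(x;\xi,\eta,\zeta)\widehat{f_1}(\xi)\widehat{f_2}(\eta)\widehat{f_3}(-\zeta)\,e(-xt)\ud\xi\ud\eta\ud\zeta,\qquad t:=\zeta-\xi-\eta. \]

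\emph{Step 1: decomposition of the form.} Let $a_\lambda(x;\xi,\eta):=\E\,\one_\Sigma(\ell_\Pi(\xi),\eta)$. If $\widehat{f_1}(\xi)\ne0$, then $\Ca_Sf_1(x)>0$ for every interval $S$ with endpoint $\xi$. By \eqref{eq:pierce}, $\ell_\Pi(\xi)\to\xi$ in probability as $\lambda\to\infty$. The functions $\phi_\pm$ are continuous off a countable set, so dominated convergence gives
\begin{equation}\label{eq:telescope}
\Lambda_\Sigma(\pi_If_1,f_2,f_3)=\int\langle a_0\rangle_x\ud x+\int_0^\infty\!\!\int\langle\partial_\lambda a_\lambda\rangle_x\ud x\ud\lambda.
\end{equation}

Let $\Sigma_\ell:=(\phi_-(\ell),\phi_+(\ell))$ be the vertical section of $\Sigma$ at $\ell$. For any $\ell,\ell'$ we can write, for almost every $\eta$,
\[ \one_\Sigma(\ell',\eta)-\one_\Sigma(\ell,\eta)=\delta_+(\ell,\ell',\eta)+\delta_-(\ell,\ell',\eta), \]
where $\delta_\pm(\ell,\ell',\cdot)$ is, up to sign, the indicator of an open interval $E$, possibly empty, such that
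\begin{equation}\label{eq:E}
E\text{ lies between }\phi_\pm(\ell)\text{ and }\phi_\pm(\ell'),\quad\text{and}\quad E\subset\Sigma_\ell\ \text{ or }\ E\subset\Sigma_{\ell'}.
\end{equation}
Indeed, if $[\phi_-(\ell),\phi_+(\ell)]$ and $[\phi_-(\ell'),\phi_+(\ell')]$ meet, take the intervals between corresponding endpoints. If they do not meet, attach the upper section to $\phi_+$ and the lower section to $\phi_-$.

The two signs are treated alike, so we drop the subscript from $\delta$ and $\phi$, and let $Z(\xi)=\xi+\phi(\xi)$. By \eqref{eq:derivative}, each sign contributes to $\partial_\lambda a_\lambda$ the symbol
\[ \sum_B\partial_\lambda u_B\;\E\,\delta(\ell_\Pi(\xi),\ell_{\Pi+B}(\xi),\eta). \]
Inside the expectation we split it into a \emph{near} part, where $Z(L_\Pi)\le\zeta\le Z(R_\Pi)$, and two \emph{far} parts, where $\zeta>Z(R_\Pi)$ or $\zeta<Z(L_\Pi)$.

\emph{Step 2: the far parts.} By symmetry it is enough to consider
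\[ a^{\mathrm{far}}:=\sum_B\partial_\lambda u_B\,\E\,\Gamma_B(\Pi),\qquad\Gamma_B(\Pi):=\delta(\ell_\Pi,\ell_{\Pi+B},\eta)\,\one_{\zeta>Z(R_\Pi)}. \]
Fix $(\xi,\eta,\zeta)$ and put $\rho:=2t/\kappa$. By \eqref{eq:E} and Lemma \ref{lem:round}, $\Gamma_B(\Pi)=0$ unless $R_\Pi\le\xi+\rho$. In particular we may assume $t>0$. We claim that, with $J:=[\xi-m\rho,\xi+\rho]$,
\begin{equation}\label{eq:local}
\begin{gathered}
\Gamma_B(\Pi)\text{ depends only on the members of $\Pi$ contained in }J,\\ \text{and it vanishes if }B\not\subset J.
\end{gathered}
\end{equation}
If $R_\Pi>\xi+\rho$, this remains true after deleting members, and $\Gamma_B=0$ before and after. If $R_\Pi\le\xi+\rho$, adding or deleting intervals not contained in $J$ does not change $R$. It changes $L$ only if $L<\xi-m\rho$ both before and after, and then $\ell=R$ by \eqref{eq:snap}. So $\ell$ does not change either. The same applies to $\Pi+B$, and \eqref{eq:local} follows.

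Integrate by parts $n=13$ times in $x$:
\[ \int\langle a^{\mathrm{far}}\rangle_x\ud x=(2\pi i)^{-n}\int\langle t^{-n}\partial_x^na^{\mathrm{far}}\rangle_x\ud x. \]
By \eqref{eq:derivative}, $\partial_x^na^{\mathrm{far}}$ is a sum of $O(1)$ expressions
\begin{equation}\label{eq:expansion}
\sum_{B_0,\dots,B_k}\Big(\partial_x^{n_0}\partial_\lambda u_{B_0}\prod_{j=1}^k\partial_x^{n_j}u_{B_j}\Big)\E\,\Delta,\qquad\Delta:=D_{B_1}\cdots D_{B_k}\Gamma_{B_0}(\Pi),
\end{equation}
with $k\le n$ and $n_0+\dots+n_k=n$. Put $b:=\max_j|B_j|$. By \eqref{eq:smooth} the coefficient in parentheses is
\[ O\big(\lambda^{-1}b^n(N+\lambda)^{-n}u_{B_0}\cdots u_{B_k}\big). \]
By \eqref{eq:local}, $\Delta$ vanishes unless every $B_j$ lies in $J$, and so unless $t\gtrsim b$. In particular, for fixed $\lambda$ the $x$-derivatives of $a^{\mathrm{far}}$ and the symbol $t^{-n}\partial_x^na^{\mathrm{far}}$ are bounded by multiples of $W\in L^1$. This justifies the integration by parts and the use of Fubini's theorem.

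Let $\Pi^*:=\Pi+B_0+\dots+B_k$. The function $\Delta$ is bounded by $2^k$, and it is constant on the boxes of a product grid with $O(\#\Pi^*)$ intervals in each of the variables $\xi,\eta,\zeta$. On a box where it is not zero we have
\[ t=t_0+(\xi_0-\xi)+(\eta_0-\eta)+(\zeta-\zeta_0), \]
where $(\xi_0,\eta_0,\zeta_0)$ is a corner, the three differences are nonnegative and $t_0\gtrsim b$. Write $(n-1)!\,t^{-n}=\int_0^\infty y^{n-1}e^{-yt}\ud y$ and apply \eqref{eq:BV} in each variable. Summing over the boxes,
\begin{equation}\label{eq:box}
|\langle t^{-n}\Delta\rangle_x|\lesssim(\#\Pi^*)^3\,b^{-n}\,V_1V_2V_3(x).
\end{equation}

It remains to count the tuples that contribute. If $\Delta\not\equiv0$, there is a $\xi$ such that all of $B_0,\dots,B_k$ lie in $(L_\Pi(\xi),R_\Pi(\xi))\setminus\{\xi\}$. This is because any other interval affects neither $L(\xi)$ nor $R(\xi)$ when added to a multiset containing $\Pi$. Given $\Pi^*$, only $O(\#\Pi^*)$ tuples of its members have this property. To see this, choose the position of $\xi$ among the endpoints, in $O(\#\Pi^*)$ ways. The tuple must then consist of members to the left of $\xi$ with the largest left endpoints and members to the right of $\xi$ with the smallest right endpoints, the inequalities with the remaining members being strict. So it is determined, up to order, by how many are taken on each side.

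Combining this count with \eqref{eq:expansion}, \eqref{eq:box} and Mecke's formula, we get
\[ |\langle t^{-n}\partial_x^na^{\mathrm{far}}\rangle_x|\lesssim\lambda^{-1}(N+\lambda)^{-13}\,\E(\#\Pi)^4\,V_1V_2V_3. \]
By \eqref{eq:U}, $\E(\#\Pi)^4\lesssim U+U^4\lesssim\lambda(N+\lambda)^{11}(1+W)^4$. Integrating in $\lambda$, we find that the far parts contribute to \eqref{eq:telescope} at most a constant times
\begin{equation}\label{eq:error}
N^{-1}\int\Psi_{f_1}V_2V_3.
\end{equation}

\emph{Step 3: the near part.} This part is estimated pointwise in $x$. By \eqref{eq:U} and \eqref{eq:Mecke} its modulus is at most $3\lambda^{-1}\E\,\mathcal N_\Sigma$, where
\[ \mathcal N_\Sigma:=\sum_{B\in\Pi}\big|\big\langle\delta(\ell_{\Pi-B},\ell_\Pi,\eta)\,\one_{Z(L_{\Pi-B})\le\zeta\le Z(R_{\Pi-B})}\big\rangle_x\big|. \]
Let now $B_1,\dots,B_\nu$ be the distinct minimal members of $\Pi$, from left to right. Put $B_j=\{-M\}$ for $j\le0$ and $B_j=\{M\}$ for $j>\nu$. For $1\le i\le\nu$ let $S_i$ be the convex hull of $B_{i-2}\cup B_{i+2}$.

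A member $B$ contributes only if $B=B_i$ for some $i$ and it has multiplicity one. Its removal affects only those $\xi$ for which $B_i$ is the nearest minimal member lying entirely to the left, or entirely to the right, of $\xi$. For these $\xi$ we have $[L_{\Pi-B_i},R_{\Pi-B_i}]\subset S_i$. The minimal members of $\Pi-B_i$ are the $B_j$, $j\ne i$, and at most one ancestor of $B_i$. The affected $\xi$ therefore form $O(1)$ intervals $A\subset S_i$ on which $L,R,\ell$ are constant, both for $\Pi$ and for $\Pi-B_i$. These intervals and values do not depend on $\Sigma$. Hence
\begin{equation}\label{eq:near}
\mathcal N_\Sigma\le\sum_{i=1}^\nu\sum_{A}\Ca_{A\cap I}f_1\cdot\Ca_{E_{i,A}}f_2\cdot\Ca_{H_i}f_3,\qquad H_i:=-[Z(\min S_i),Z(\max S_i)],
\end{equation}
where $E_{i,A}$ is as in \eqref{eq:E} with $\ell,\ell'\in S_i$.

The $S_i$ have bounded overlap. So do the $H_i$, because $Z$ increases, and the $E_{i,A}$, because $\phi$ is piecewise monotone. H\"older's inequality with \eqref{eq:overlap} and \eqref{eq:exponents} now gives
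\begin{equation}\label{eq:near2}
\mathcal N_\Sigma\lesssim\V_I^{r_1}f_1\cdot V_2V_3\qquad\text{and}\qquad\mathcal N_\Sigma\lesssim\mu^\theta\,V_1^{1-\theta}V_2V_3,\quad\mu:=\max_i\Ca_{S_i}f_1.
\end{equation}

We discard the extreme values of $\lambda$. The probability that $\Pi\ne\emptyset$ is at most $U$. By \eqref{eq:U} and the first bound in \eqref{eq:near2}, the range $\lambda\le N^{-3}$ therefore contributes at most a constant times \eqref{eq:error}.

For $\lambda\ge1$ put $\sigma:=\lambda^{-1/(r_1+2)}$. Cut $X$, from left to right, into closed intervals $S$ with $\Ca_Sf_1(x)=\sigma$, followed by one with $\Ca_Sf_1(x)\le\sigma$. There are at most $(V_1/\sigma)^{r_1}$ intervals of the first kind. By \eqref{eq:pierce}, each of them contains a member of $\Pi$ except with probability $e^{-c/\sigma}$. If they all do, then every $S_i$, which contains at most five minimal members, is covered by eight of our intervals, and $\mu\le8\sigma$. In any case $\mu\le V_1$. Thus
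\[ \E\,\mu^\theta\lesssim\lambda^{-\beta}\big(1+V_1^{r_1+\theta}\big),\qquad\beta:=\frac\theta{r_1+2}. \]
By the second bound in \eqref{eq:near2}, the range $\lambda\ge N^{1/\beta}$ also contributes at most a constant times \eqref{eq:error}. We have shown that
\begin{equation}\label{eq:summary}
|\Lambda_\Sigma(\pi_If_1,f_2,f_3)|\lesssim\int\Big(|\langle a_0\rangle_x|+\sum_\pm\int_{N^{-3}}^{N^{1/\beta}}\E\,\mathcal N_\Sigma\,\frac{\mathrm d\lambda}\lambda+N^{-1}\Psi_{f_1}V_2V_3\Big)\ud x.
\end{equation}

\emph{Step 4: conclusion.} For $\lambda=0$ we have $\Pi=\emptyset$. So $\langle a_0\rangle_x$ is a sum of $m$ products $\pi_{A\cap I}f_1\cdot\pi_{\Sigma_\ell}f_2\cdot f_3$, with $A$ and $\ell$ independent of $\Sigma$. Part i) follows from \eqref{eq:summary} and \eqref{eq:near2}.

For ii) put $\alpha:=1/2-1/r$. This is where disjointness is used. For fixed $i,A$, the intervals $E_{i,A}$ of the different strips lie in their sections over two fixed points $\ell,\ell'$, by \eqref{eq:E}. They therefore have overlap at most $2$. Apply Cauchy-Schwarz to \eqref{eq:near}, and then H\"older's inequality and \eqref{eq:overlap}:
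\begin{align*}
\sum_\Sigma\mathcal N_\Sigma&\lesssim\Big(\sum_{i,A}(\Ca_Af_1)^2\sum_\Sigma(\Ca_{E_{i,A}(\Sigma)}f_2)^2\Big)^{1/2}\Big(\sum_\Sigma\sum_i(\Ca_{H_i(\Sigma)}h_\Sigma)^2\Big)^{1/2}\\
&\lesssim(\#\Pi)^{2\alpha}N^\alpha\,\V^rf_1\,\V^rf_2\,\V^r\mathbf h.
\end{align*}
For $\lambda\le N^{1/\beta}$ we have $\E(\#\Pi)^{2\alpha}\le U^{2\alpha}\lesssim N^{6\alpha/\beta}(1+W)$, and the integral in $\lambda$ costs $\log N\lesssim N^\alpha$. In the same way the terms $|\langle a_0\rangle_x|$ add up to $O(N^\alpha\V^rf_1\V^rf_2\V^r\mathbf h)$. The last terms in \eqref{eq:summary} add up to at most $\Psi_{f_1}\V^rf_2\V^r\mathbf h$. This proves ii).
\end{proof}

\subsection{Decomposition lemmas}\label{sec:decomp}
From now on $|f|\le\one_F$ and $|g|\le\one_G$, with $F,G$ of finite measure. Let $\Psi_f$ and $\Psi_g$ be the functions of \S\ref{sec:random}, built with the exponents $r_1$ and $r_2$ respectively. We first estimate a single convex set. No transversality is needed for this.

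\begin{proposition}\label{prop:single}
If $\omega\subset X\times X$ is convex and contained in a rectangle $I\times J$, then for $h\in L^2\cap L^3$
\[ |\Lambda_\omega(f,g,h)|\lesssim\int\big(\log N\cdot\V_I^{r_1}f\;\V_J^{r_2}g+N^{-1}\Psi_f\Psi_g\big)\,\V^{r_3}h. \]
\end{proposition}

\begin{proof}
Use the coordinates $\xi_1=\xi$, $\xi_2=\eta$, $\xi_3=-\xi-\eta$, which play symmetric roles in $\Lambda_\omega$. Let $I_j$ be the range of $\xi_j$ on $\omega$. The circumscribed hexagon $\{\xi_j\in I_j,\ j=1,2,3\}$ lies in $I\times J$. Its form is $\int\pi_{I_1}f\,\pi_{I_2}g\,\pi_{I_3}h$, which obeys the stated bound.

Up to a null set, the complement of $\omega$ in the hexagon consists of six corners, some possibly empty. Each is bounded by a side $\xi_i=\sup I_i$, a side $\xi_j=\inf I_j$ with $j\ne i$, and an arc of $\partial\omega$ along which $\xi_i$ and $\xi_j$ increase together. Such a corner is a curved strip with $\kappa=1$, both in the coordinates $(\xi_i,\xi_j)$ and in the coordinates $(\xi_j,\xi_i)$. Choose the order so that the first coordinate is $\xi_1$ or $\xi_2$. The form of the corner is unchanged if $f,g$ are replaced by $\pi_If,\pi_Jg$. Now apply Proposition \ref{prop:strips} i), with $f_1=f$ or $f_1=g$ and the exponents permuted accordingly.
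\end{proof}

To exploit disjointness we need two geometric facts. Call a convex subset $\tau$ of a convex set $\omega$ \emph{thick} if
\begin{equation}\label{eq:thick}
|\omega\cap B(z,\rho)|\gtrsim\rho^2\qquad\text{for all }z\in\tau\text{ and }0<\rho\le\diam\tau.
\end{equation}

\begin{lemma}\label{lem:cut}
Let $\kappa=1/(8K)$. Up to a null set, and possibly after exchanging $\xi$ and $\eta$, each $\omega\in\Omega$ is the disjoint union of a curved strip contained in $\omega$ and at most two thick subsets.
\end{lemma}

\begin{proof}
We may assume that the horizontal projection $(a,b)$ of $\omega$ is at least as long as the vertical one, and put $d=b-a$. Over $(a,b)$ write $\omega=\{\phi_-<\eta<\phi_+\}$, with $\phi_-$ convex and $\phi_+$ concave, and let $v=\phi_+-\phi_-$. Join a leftmost and a rightmost point of $\overline\omega$ by a chord. Its slope $\vartheta$ lies in $[-1,1]$.

A convex set $\tau\subset\omega$ is thick as soon as it contains a vertical segment of length $l\gtrsim\diam\tau$. Indeed, consider the triangle spanned by this segment and the horizontally farther end of the chord. It lies in $\overline\omega$, and $l\le d$. Its part within horizontal distance $l/4$ of the segment has area at least $l^2/8$ and diameter $O(l)$. Contracting this part towards $z$ gives \eqref{eq:thick}.

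Suppose first that $\vartheta<-1+2\kappa$. Then $\xi+\eta$ varies by at most $2\kappa d+2\sup v$ on $\omega$. Transversality forces $\sup v\ge d/(4K)$, so $\omega$ itself is thick.

Suppose now that $\vartheta\ge-1+2\kappa$. By concavity the sets $\{v(\xi)>\kappa(\xi-a)\}$ and $\{v(\xi)>\kappa(b-\xi)\}$ are intervals $(a,a')$ and $(b',b)$, possibly empty. Consider the parts of $\omega$ over $(a,a')$ and over $(\max(a',b'),b)$. If $l$ is the supremum of $v$ over one of them, then that part has width at most $l/\kappa$ and diameter $O(l/\kappa)$. So both are thick. What remains lies over $(a',b')$. There the nonnegative concave functions measuring the vertical distance from the chord to $\phi_\pm$ are at most $\kappa\min(\xi-a,b-\xi)$, so their slopes lie in $[-\kappa,\kappa]$. Hence $\phi_\pm$ have slopes at least $-1+\kappa$, and this part is a curved strip.
\end{proof}

The bounding boxes of the thick pieces may overlap heavily, for instance when the pieces accumulate at a point. We repair this with the heavy path decomposition of Sleator and Tarjan \cite{SlT}.

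\begin{lemma}\label{lem:cover}
Each thick piece given by Lemma \ref{lem:cut} can be covered by $O(1)$ disjoint half-open rectangles parallel to the axes, in such a way that every point of the plane lies in $O(\log N)$ of all these rectangles.
\end{lemma}

\begin{proof}
By \eqref{eq:thick} and the disjointness of $\Omega$, a square of side $\rho$ meets only $O(1)$ thick pieces of diameter at least $\rho$. Cover each piece $\tau$ by the $O(1)$ dyadic squares $Q$ that meet it and have side in $(\frac12\diam\tau,\diam\tau]$. These $O(N)$ squares form a forest under inclusion. Link each square that has children to one child with the largest number of descendants. This splits the forest into paths. Passing to any other child at least halves the size of the subtree, so the squares containing a given point belong to $O(\log N)$ paths.

For a pair $(\tau,Q)$, let $Q^-$ be the largest square below $Q$ in its path that does not meet $\tau$, or the empty set if there is none. Then $\tau\cap Q\subset Q\setminus Q^-$, and $Q\setminus Q^-$ is a disjoint union of at most four rectangles. If $z\in Q\setminus Q^-$, then the smallest square of the path that contains $z$ lies in $Q$ and meets $\tau$. For a given $z$ and a given path this leaves $O(1)$ pairs $(\tau,Q)$.
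\end{proof}

\subsection{Proof of the main theorem}\label{sec:end}
Let $1<p_1,p_2,p_3<\infty$ with $\sum1/p_i=1$. Let $f,g$ be as above and $(\sum_\omega|h_\omega|^2)^{1/2}\le\one_H$ with $|H|<\infty$. We consider restricted type estimates
\begin{equation}\label{eq:restricted}
\sum_{\omega\in\Omega}|\Lambda_\omega(f,g,h_\omega)|\lesssim A\,|F|^{1/p_1}|G|^{1/p_2}|H|^{1/p_3}.
\end{equation}

\begin{proposition}\label{prop:sqrt}
For any $N$ convex sets in $X\times X$, estimate \eqref{eq:restricted} holds with $A=\sqrt N$.
\end{proposition}

\begin{proof}
At most one $p_i$ is smaller than $2$. So we can choose $r_i>\max(2,p_i')$ with $\sum1/r_i>1$. Take $\theta$ so small that \eqref{eq:exponents} holds and $p_i(1-\theta)>r_i'$. Use Proposition \ref{prop:single} with $I=J=\R$ and with the parameter $N$ there equal to $2$. With Cauchy-Schwarz it bounds the left side of \eqref{eq:restricted} by a multiple of $\sqrt N\int\Psi_f\Psi_g\V^{r_3}\mathbf h$. Conclude by \eqref{eq:Psi} and \eqref{eq:VC}.
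\end{proof}

\begin{proposition}\label{prop:local}
For $N$ disjoint $K$-transversal convex sets and $p_1,p_2,p_3\ge2$, estimate \eqref{eq:restricted} holds with $A=N^\eps$, for every $\eps>0$.
\end{proposition}

\begin{proof}
Take $r_1=r_2=r_3=5/2$ and $\theta=1/10$. Then \eqref{eq:exponents} holds, and \eqref{eq:Psi} is valid for all $t\ge2$. Let $2<r<5/2$, and decompose each $\omega$ by Lemma \ref{lem:cut}.

The curved strips form two disjoint families, according to whether $\xi$ and $\eta$ were exchanged. Apply Proposition \ref{prop:strips} ii) to each family, with $f_1=f$ or $f_1=g$. By \eqref{eq:Psi} and \eqref{eq:VC}, the strips satisfy \eqref{eq:restricted} with $A=N^{C(r-2)}$, where $C$ is absolute.

Cut the thick pieces by the $O(N)$ rectangles $I\times J$ of Lemma \ref{lem:cover}, and apply Proposition \ref{prop:single} to each of the resulting convex sets. Every $h_\omega$ is used $O(1)$ times, and $\V^{5/2}\le\V^r$. So by Cauchy-Schwarz the thick pieces contribute at most a constant times
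\[ \int\Big(\log N\Big(\sum_{I\times J}(\V_I^rf\;\V_J^rg)^2\Big)^{1/2}+\Psi_f\Psi_g\Big)\V^r\mathbf h. \]
Fix $x$ with $\V^rf(x)$ and $\V^rg(x)$ finite. The function of intervals
\[ \mu_f([a,b)):=\V^r_{(-\infty,b)}f(x)^r-\V^r_{(-\infty,a)}f(x)^r \]
is additive, dominates $\V^r_{[a,b)}f(x)^r$, and is bounded by $\V^rf(x)^r$. Define $\mu_g$ likewise. By Lemma \ref{lem:cover},
\[ \sum_{I\times J}(\V_I^rf\;\V_J^rg)^r\le\sum_{I\times J}\mu_f(I)\mu_g(J)\lesssim\log N\,(\V^rf\;\V^rg)^r. \]
Passing from $\ell^r$ to $\ell^2$ costs $O(N^{1/2-1/r})$. Hence the thick pieces satisfy \eqref{eq:restricted} with $A=N^{1/2-1/r}\log^2N$. It remains to take $r$ close to $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose that $1/p_i>1/2$ for some $i$. The point $(1/p_1,1/p_2,1/p_3)$ is then a convex combination of a point of the open triangle with $i$-th coordinate $1/2$ and one with $i$-th coordinate close to $1$. The weight of the latter is as close to $2/p_i-1$ as we wish. Taking the geometric mean of Propositions \ref{prop:local} and \ref{prop:sqrt}, we obtain \eqref{eq:restricted} with $A=N^{1/p_i-1/2+\eps}$.

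Thus \eqref{eq:restricted} holds with $A=N^{\gamma+2\eps}$ for all triples in a neighborhood of $(p,q,s')$. Write $h_\omega=h\,\epsilon_\omega$, where $\sum_\omega|\epsilon_\omega(x)|^2\le1$. A trilinear form that is of restricted type in a neighborhood of a point of the open triangle is of strong type at that point, with a comparable constant (see \cite[Chapter 3]{Thiele}). Apply this to $\sum_\omega\Lambda_\omega(f,g,h\epsilon_\omega)$ and take the supremum over $h$ and $\{\epsilon_\omega\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:triangles}

The upper bound follows from Proposition \ref{prop:sqrt} by the same interpolation. For the lower bound we use the tree construction behind divergent rearrangements of Haar series, in the spirit of Karagulyan \cite{Karagulyan}; compare also the counterexample of Grafakos and Kalton \cite{GK}.

Take a binary tree whose internal vertices $v$ have depths $l(v)\in\{0,\dots,N-1\}$. Number its leaves $0,\dots,2^N-1$ from left to right, and let $i(v)$ be the first leaf of the right subtree of $v$. Attach a variable $y_v\in\T=\R/\Z$ to each $v$. A point $y=(y_v)$ determines a path from the root, which turns right at $v$ exactly when $y_v\in[0,1/2)$. Let $\iota(y)$ be the leaf it reaches, and let $E_v$ be the set of $y$ for which it visits $v$.

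Choose real trigonometric polynomials $P_i(y)$ that approximate $\one_{\iota=i}$ closely in $L^{4pq}$. For large integers $Q$ and $H$ put
\[ \alpha_l:=Q^{2^{N+2}l},\qquad c_v:=\alpha_{l(v)}Q^{2i(v)-1},\qquad y(x):=(c_vx)_v, \]
and define
\[ f(x):=\sum_iP_i(y(x))\,e(HQ^{2i}x),\qquad g:=\overline f. \]
The $c_v$ are distinct powers of $Q$, and we order the vertices accordingly. Consider the triangles
\[ \omega_l:=\big\{\alpha_l/Q<\xi+\eta<\alpha_l\,\xi/H,\ \ \xi<HQ^{2^{N+1}}\big\},\qquad0\le l<N. \]
They are disjoint, because $\xi+\eta$ has disjoint ranges on them.

Take $Q$ large, and then $H$ much larger. Consider a frequency $\xi$ of the $i$-th term of $f$ and a frequency $\eta$ of the $i'$-th term of $g$. If $i\ne i'$, then $|\xi+\eta|\ge H$ and the pair lies outside all the closed triangles. If $i=i'$, then $\xi/H$ is close to $Q^{2i}$, and $\xi+\eta=\sum_vk_vc_v$ with integers $k_v$ bounded independently of $Q$ and $H$. This pair lies on no boundary. It lies in $\omega_l$ if and only if $k\ne0$ and the last $v$ with $k_v\ne0$ satisfies
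\[ l(v)=l,\qquad k_v>0,\qquad i(v)\le i. \]
Let $\Delta_v$ be the projection onto the characters of $y$ whose last nonzero coordinate is at $v$ and is positive. We have shown that $\pi_{\omega_l}(f,g)(x)=G_l(y(x))$, where
\[ G_l:=\sum_{l(v)=l}\Delta_v\sum_{i\ge i(v)}P_i^2. \]

Now $\one_{\iota\ge i(v)}$ is the sum of $\one_{E_v}\one_{[0,1/2)}(y_v)$ and a function of the variables of the strict ancestors of $v$. These ancestors precede $v$, and they also determine $E_v$. Hence
\[ \Delta_v\one_{\iota\ge i(v)}=\one_{E_v}\,w(y_v), \]
where $w\ne0$ is the positive frequency part of $\one_{[0,1/2)}$. The sets $E_v$ with $l(v)=l$ form a partition. So if the approximation is close enough, then $\|G_l\|_{L^1}\ge\frac12\|w\|_{L^1}$ for every $l$, while $\sum_i|P_i|$ has norm at most $2$ in $L^p$ and in $L^q$.

As $Q\to\infty$ the point $y(x)$, $x\in\T$, becomes equidistributed. For large $Q$ we therefore have $\|f\|_{L^p(\T)},\|g\|_{L^q(\T)}\le3$ and
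\[ \|T_\Omega(f,g)\|_{L^s(\T)}\ge N^{-1/2}\sum_l\|\pi_{\omega_l}(f,g)\|_{L^1(\T)}\gtrsim\sqrt N. \]
Transferring to the line as in the introduction completes the proof. \qed

\section{Application to bilinear multipliers}\label{sec:application}

The loss in Theorem \ref{mainthm} is small enough to give statements about infinite collections. The second one below extends to convex sets the application to disjoint squares made in \cite{BV1}.

\begin{corollary}
Let $\Omega$ be a countable collection of disjoint $K$-transversal convex sets.
\begin{enumerate}[i)]
\item If $p,q\ge2$, $1<s\le2$ and $r>2$, then
\[ \Big(\sum_{\omega\in\Omega}\|\pi_\omega(f,g)\|_{L^s}^r\Big)^{1/r}\lesssim_{p,q,r,K}\|f\|_{L^p}\|g\|_{L^q}. \]
\item If $1\le\beta<\min(2,p,q,s')$, then for all coefficients $\mathbf a=\{a_\omega\}$
\[ \Big\|\sum_{\omega\in\Omega}|a_\omega\pi_\omega(f,g)|\Big\|_{L^s}\lesssim_{p,q,\beta,K}\|\mathbf a\|_{\ell^\beta}\|f\|_{L^p}\|g\|_{L^q}. \]
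In particular $\sum_\omega a_\omega\one_\omega$ is a bounded bilinear multiplier, and the series defining it converges absolutely almost everywhere.
\end{enumerate}
\end{corollary}

\begin{proof}
Normalize $\|f\|_{L^p}=\|g\|_{L^q}=1$. For i), let $\Omega'$ consist of any $n$ of the sets. Since $s\le2$, Minkowski's inequality and Theorem \ref{mainthm} give
\[ \Big(\sum_{\omega\in\Omega'}\|\pi_\omega(f,g)\|_{L^s}^2\Big)^{1/2}\le\|T_{\Omega'}(f,g)\|_{L^s}\lesssim n^\eps. \]
So the $n$-th largest of these norms is $O(n^{\eps-1/2})$, which is $r$-summable for small $\eps$.

For ii), rank the sets by decreasing $|a_\omega|$ and let $\Omega_n$ consist of those with rank in $[2^n,2^{n+1})$. On $\Omega_n$ we have $|a_\omega|\le2^{-n/\beta}\|\mathbf a\|_{\ell^\beta}$. By Cauchy-Schwarz and Theorem \ref{mainthm},
\[ \Big\|\sum_{\omega\in\Omega_n}|a_\omega\pi_\omega(f,g)|\Big\|_{L^s}\lesssim2^{n(1/2+\gamma+\eps-1/\beta)}\|\mathbf a\|_{\ell^\beta}. \]
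The hypothesis says that $1/2+\gamma<1/\beta$, so these bounds are summable in $n$ for small $\eps$.
\end{proof}

\end{document}
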